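\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Rr}{\mathcal{R}}

\begin{document}

\title{Determination of a potential and of a metric\\ from finitely many point sources}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the inverse problem for the Schr\"odinger equation in $\R^d$, $d\ge2$, with
data produced by finitely many sources on an energy interval. We prove that $d+1$ point
sources surrounding the unknown region determine an arbitrary smooth potential.
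Likewise, $d+1$ boundary inputs per energy suffice for the impedance boundary map.
We also prove that finitely many point sources determine a Riemannian metric and a
potential simultaneously, up to an isometry. Here one of the two media being compared
satisfies a convexity condition and a condition on cut points, and the other is
arbitrary. No smallness, symmetry, analyticity or genericity is assumed.
\end{abstract}

\section{Introduction}

Our subject is the equation
\begin{equation}\label{eq}
 -\Delta_g\psi+v(x)\psi=E\psi,\qquad x\in\R^d,\quad d\ge2,
\end{equation}
where
\begin{equation}\label{medium}
\begin{aligned}
 &g\text{ is a smooth Riemannian metric and }v\text{ is smooth and real},\\
 &g\text{ is Euclidean and }v=0\text{ outside some ball}.
\end{aligned}
\end{equation}
We call the pair $(g,v)$ a medium. It is unknown only in a set $D$, where
\begin{equation}\label{dom}
 D\text{ is a bounded domain},\quad \partial D\in C^\infty,\quad
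 \R^d\setminus\bar D\text{ is connected}.
\end{equation}
For Euclidean $g$, \eqref{eq} is the Schr\"odinger equation. The case $g=c^{-2}dx^2$
describes acoustic waves with sound speed $c$.

The Gel'fand problem \cite{G} asks for the medium in $D$, given all boundary
measurements. For Euclidean $g$ one energy is enough \cite{SU,N,B}. Isaev and Novikov
\cite{IN} gave a reconstruction in which the measurements are represented by the
impedance boundary map. They also related this map to the field $R^+(x,y,\sqrt E)$ of a
point source at $y$. Metrics are determined by the data at all energies \cite{BKu},
and uniqueness at zero energy was recently announced in \cite{O}.

All these results use infinitely many sources. For $d\ge3$ their data also depend on
more variables than the medium does. An experiment has only finitely many sources, and
this leads to the following question.

\medskip
{\bf Problem 1.1.} Let $y_1,\dots,y_N\in\R^d\setminus\bar D$. Do the fields
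$R^+(x,y_i,\sqrt E)$, for $x\in\partial D$ and $E$ in an interval, determine the medium?
\medskip

These data depend on $d$ variables, so the problem is formally determined. In the time
domain it is the inverse problem for the wave equation with finitely many impulsive
sources, and it has been studied for a long time; see \cite{Ro}. The
Bukhgeim--Klibanov method \cite{BK} does not apply directly, because it needs an
initial state that does not vanish in $D$. Classical results for impulsive point
sources or plane waves assume smallness, analyticity or genericity \cite{Ro,St}.
The single measurement results of \cite{HLO,FK} use a source into which infinitely
many waves are encoded.

The closest earlier work is due to Rakesh and Salo \cite{RS1,RS2}. They proved that two
plane waves with opposite directions determine a potential. Their idea is to apply
Carleman estimates on the two sides of one wave front, so that the boundary terms on
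the front cancel. The point source version in \cite{RS1} therefore needs a second wave
that converges to the source. The method was extended to a known Riemannian background
in \cite{MS}. Oksanen, Rakesh and Salo proved that finitely many plane waves
distinguish the Euclidean metric from all others \cite{ORS1}. In \cite{ORS2} they
compared two non-Euclidean media under convexity and no-caustics assumptions. There the
data include, for each plane wave, a ``complementary solution'' on the other side of
its front. As far as we know, no global uniqueness theorem for Problem 1.1 itself was
available for general smooth potentials in all dimensions, or for variable metrics.

We prove such theorems here. Only the outgoing fields of the sources are used. We keep
the idea of cancelling boundary terms from \cite{RS1}, but make the cancellation take
place between \emph{different} fronts. To do so, we differentiate each wave along its
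rays until its value on the front becomes an expression in the unknown coefficients
alone. The boundary term is then an odd polynomial in the direction of the ray. A
positive combination of these terms vanishes as soon as the rays arrive from all sides.

Section 2 describes the data and Section 3 states the results. Sections 4 and 5 contain
their proofs. Two technical statements used there are proved in Section 6.

\section{Point source data}

Let $R(x,y,k)$ be the kernel of $(-\Delta_g+v-k^2)^{-1}$, $\operatorname{Im}k>0$. For
$x\ne y$ it is holomorphic in the open first quadrant of $k$ and continuous up to the
half-axis $k>0$; see \cite{DZ}. Its boundary value $R^+(x,y,\sqrt E)$ is the outgoing
field of a source at $y$. (Our sign is opposite to that of \cite{IN}.)

Suppose that two media agree outside $D$, that $y\notin\bar D$, and that $R_1^+=R_2^+$
for $x\in\partial D$ and $E$ in an open interval. Uniqueness for the exterior Dirichlet
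problem and analytic continuation in $k$ give
\begin{equation}\label{ext}
 R_1(x,y,k)=R_2(x,y,k),\qquad x\notin\bar D,\quad \operatorname{Im}k\text{ large}.
\end{equation}

For Euclidean $g$ and $\alpha\in\R$, put
$[\psi]_\alpha=(\cos\alpha\,\psi-\sin\alpha\,\partial_\nu\psi)|_{\partial D}$, where
$\nu$ is the outward normal. As in \cite{IN}, the impedance boundary map is given by
\[
 \hat M_{\alpha,v}(E)[\psi]_\alpha=[\psi]_{\alpha-\pi/2}
\]
for solutions $\psi$ of \eqref{eq} in $D$. It is defined for $E$ outside a discrete set.

For large $\operatorname{Im}k$ we have $R(x,y,k)=\int e^{ikT}U(T,x,y)\,dT$, where
\[
 (\partial_T^2-\Delta_g+v)U=\delta(T)\delta_y(x),\qquad U=0\text{ for }T<0 .
\]
Let $\tau_y(x)$ be the $g$-distance from $y$ to $x$. We call $x$ \emph{regular for} $y$
if $x\ne y$, the minimizing geodesic from $y$ to $x$ is unique, and $x$ is not conjugate
to $y$ along it. We use three classical facts; see \cite{DH} and \cite[\S17.4]{H}.

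\medskip\noindent
(F1) $U=0$ for $T<\tau_y(x)$. For $T>0$ the wave front set of $U$ consists exactly of
the points $(T,\gamma(T);\lambda,-\lambda\dot\gamma(T)^\flat)$, where $\lambda\neq0$ and
$\gamma$ is a unit speed geodesic with $\gamma(0)=y$.

\medskip\noindent
(F2) Let $x_0$ be regular for $y$. Near $(\tau_y(x_0),x_0)$, $U$ is conormal to the front
$T=\tau_y(x)$ and has a Hadamard expansion. Convolving $U$ in $T$ with
$T_+^{(d-3)/2}$, we obtain a function $u(T-\tau_y(x),x)$ such that
\begin{equation}\label{front}
 u(t,x)\text{ is smooth for }0\le t\le t_0\text{ and }x\text{ near }x_0,\qquad
 a(x):=u(0,x)>0 .
\end{equation}
The amplitude $a$ does not depend on $v$.

\medskip\noindent
(F3) At a regular point, the Laplace transform of this expansion gives
$R(x,y,i\kappa)>0$ for large $\kappa$ and
$d_x\log R(x,y,i\kappa)=-\kappa\,d\tau_y+O(1)$ as $\kappa\to+\infty$.

\section{Main results}

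Throughout, $D$ satisfies \eqref{dom}, the sources $y_i$ lie outside $\bar D$, and
$I_i\subset(0,\infty)$ are arbitrary nonempty open intervals.

\begin{Theorem}\label{T1}
Let $g$ be Euclidean and let $y_0,\dots,y_d$ be the vertices of a nondegenerate simplex.
Let $v_1,v_2$ satisfy \eqref{medium} and agree outside $D$. Assume that
$\supp(v_1-v_2)$ lies in the interior of the simplex. If
\begin{equation}\label{data}
 R_1^+(x,y_i,\sqrt E)=R_2^+(x,y_i,\sqrt E),\qquad x\in\partial D,\quad E\in I_i,
\end{equation}
for all $i$, then $v_1=v_2$.
\end{Theorem}

The condition on the support is automatic if the interior of the simplex contains
$\bar D$. The next result concerns the impedance boundary map. We write $R_0$, $R_0^+$
for the kernels of the free Euclidean medium.

\begin{Theorem}\label{T2}
Let $g$ be Euclidean, $D$ convex and $\alpha\in\R$. Let $v_1,v_2\in C_c^\infty(D)$ be
real, with $\supp(v_1-v_2)$ in the interior of the simplex with vertices
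$y_0,\dots,y_d$. Suppose that
\[
 \big(\hat M_{\alpha,v_1}(E)-\hat M_{\alpha,v_2}(E)\big)
 \big[R_0^+(\cdot,y_i,\sqrt E)\big]_\alpha=0
\]
for all $i$ and all $E\in I_i$ at which both maps are defined. Then $v_1=v_2$.
\end{Theorem}

The proofs of Theorems \ref{T1} and \ref{T2} are in Section 4.

For an unknown metric we need two conditions on $g_1$. The first is a strictly convex
foliation, as in \cite{SUV}.

\medskip\noindent
(A) There is a smooth function $\vartheta$ on a neighbourhood of $\bar D$ such that
$\bar D=\{\vartheta\le0\}$ and $\Hess_{g_1}\vartheta>0$.

\medskip\noindent
(B) For each $x\in\bar D$, every unit covector at $x$ is within distance
$\varepsilon_d$ of $d\tau_{y_i}(x)$ for some $i$ such that $x$ is regular for $y_i$.

\medskip\noindent
Here $\varepsilon_d>0$ is a constant that depends only on $d$. It is fixed in
Subsection 5.1.

\begin{Theorem}\label{T3}
Let the media $(g_1,v_1)$ and $(g_2,v_2)$ satisfy \eqref{medium} and agree outside $D$.
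Let $g_1$ and the sources $y_1,\dots,y_N$ satisfy {\rm(A)} and {\rm(B)}. If \eqref{data}
holds for all $i$, then there is a diffeomorphism $F$ of $\R^d$ such that
\[
 F=\mathrm{id}\ \text{ outside }D,\qquad F^*g_2=g_1,\qquad v_2\circ F=v_1 .
\]
\end{Theorem}

Section 5 is devoted to the proof. A conformal diffeomorphism of $\R^d$ is real analytic,
so it is the identity if it is the identity outside $D$. This gives the following.

\begin{Corollary}
If $g_j=c_j^{-2}dx^2$ with $c_j>0$ in Theorem \ref{T3}, then $c_1=c_2$ and $v_1=v_2$.
\end{Corollary}

\begin{Remark}
Suppose that $\bar D$ lies in the interior of a simple manifold $M\subset(\R^d,g_1)$,
and that every point of $\bar D$ is regular for every point of $\partial M$. The map
$(x,y)\mapsto d\tau_y(x)$ is continuous on $\bar D\times\partial M$, and for each $x$ it
covers the unit sphere. Hence (B) holds for every sufficiently fine finite net in
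$\partial M$. Condition (A) holds, for example, if $D$ is a geodesic ball in $M$ and
the curvature in $M$ is nonpositive. The metric need not be close to the Euclidean one,
and no geometric condition is placed on $g_2$.
\end{Remark}

\begin{Remark}
The intervals $I_i$ may be disjoint. Thus it is enough to use one source at each energy.
\end{Remark}

\begin{Remark}
The proofs use in an essential way that the rays reach each point from all sides. They
do not settle Problem 1.1 for a single source, and we do not claim that the number $d+1$
is minimal. We also do not treat stability or non-smooth media.
\end{Remark}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}

\subsection{Preliminaries}

The material of this subsection is local and is used again in Section 5. Let $g$ be a
metric near a point $x_0$, and let $\vartheta$ satisfy
\begin{equation}\label{theta}
 \vartheta(x_0)=0,\qquad d\vartheta(x_0)\ne0,\qquad \Hess_g\vartheta(x_0)>0 .
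\end{equation}
Let $\Omega$ be a small coordinate ball about $x_0$ and put
$\Omega^+=\Omega\cap\{\vartheta>0\}$. Set
\[
 \varphi=\vartheta-\epsilon|x-x_0|^2,
\]
where $\epsilon>0$ is so small that $\Hess_g\varphi(x_0)>0$. Fix
$\chi\in C_c^\infty(\Omega)$ equal to $1$ near $x_0$. For a large parameter $s$ define
\[
 \|f\|_l=\sum_{|\beta|\le l}s^{l-|\beta|}\,
 \|e^{s\varphi}\partial^\beta(\chi f)\|_{L^2}.
\]

These norms will be applied only to fixed smooth real functions that vanish in
$\Omega^+$. On their supports $\varphi\le-\epsilon|x-x_0|^2$. Therefore commuting $\chi$
with a differential operator costs $O(e^{-cs})$, $c>0$. We write $X\lesssim Y$ if
$X\le CY+O(e^{-cs})$ for large $s$, with $C$ independent of $s$. Note that
\begin{equation}\label{lower}
 x_0\in\supp f\quad\Longrightarrow\quad s^{-1}\log\|f\|_0\to0\ \text{ as }s\to\infty .
\end{equation}
The symbol $\Rr_l$ stands for any differential operator in $x$ of order at most $l$ with
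smooth coefficients. These coefficients may also depend on $t$.

Let $\tau$ be a smooth function with $|d\tau|_g=1$. Put $p=d\tau$ and
$\partial_\omega=g^{ab}p_a\partial_b$. Assume that the rays are transversal to
$\{\vartheta=0\}$:
\begin{equation}\label{trans}
 \partial_\omega\vartheta(x_0)\ne0 .
\end{equation}
Let $A=g^{ab}\partial_a\partial_b+\Rr_1$ have real coefficients independent of time. In
the coordinates $(t,x)$, $t=T-\tau(x)$, the operator $\partial_T^2-A$ becomes
\begin{equation}\label{P}
 P=L\partial_t-A,\qquad L=2\partial_\omega+(A\tau-\tau A1).
\end{equation}
The function $u$ of \eqref{front}, extended by zero to $t<0$, solves the wave equation.
Hence
\begin{equation}\label{transport}
 Pu=0\ \text{ for }t\ge0,\qquad La=0 .
\end{equation}

For small $\Omega$ we have the estimates
\begin{align}
 \|f\|_l&\lesssim s^{-1}\|Lf\|_l,\label{e1}\\
 \|f\|_2&\lesssim\|Af\|_0+s\|f\|_1,\label{e2}\\
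 \|f\|_3&\lesssim s^{1/2}\|g^{ab}\partial_a\partial_bf\|_1 .\label{e3}
\end{align}
For $l=0$, \eqref{e1} follows from \eqref{trans} and the identity
\[
 \int e^{2s\varphi}fLf=-\int(2s\,\partial_\omega\varphi+O(1))e^{2s\varphi}f^2
\]
for compactly supported $f$. For $l>0$ apply this to the derivatives of $f$ and absorb
the commutators. Estimate \eqref{e2} is the usual elliptic estimate for
$e^{s\varphi}\chi f$. Finally, the elliptic Carleman estimate with a strictly convex
weight reads $\|f\|_2\lesssim s^{1/2}\|g^{ab}\partial_a\partial_bf\|_0$; see
\cite[Ch.~28]{H}. Applying it to $f$ and $\partial f$ gives \eqref{e3}.

The main estimate involves the two quadratic expressions
\begin{align}
 \mathcal B_p(f)&=\Big\langle p,\ \big(|df|^2-s^2|d\varphi|^2f^2\big)\,d\varphi
       -2\langle d\varphi,df\rangle\,df\Big\rangle,\label{B}\\
 \mathcal E_p(f)&=(\partial_\omega f)^2+s^2(\partial_\omega\varphi)^2f^2 ,\label{E}
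\end{align}
where inner products are taken with respect to $g$. The first one has no sign, but it
is \emph{linear in $p$}.

\begin{Proposition}\label{P1}
Assume \eqref{theta} and \eqref{trans}, and let $\Omega$ and $t_0$ be small. Let
$w\in C^\infty([0,t_0]\times\bar\Omega)$ be real and vanish for $x\in\Omega^+$. Let
$n\in\{1,2\}$ and let $b(x)$ be smooth and nonvanishing. Put
\[
 Y=bL^nw,\qquad f=e^{s\varphi}\chi\,Y(0,\cdot).
\]
Then for every $M\ge1$ and all $s\ge s_0(M)$,
\begin{equation}\label{main}
\begin{aligned}
 s\int\mathcal B_p(f)\,dx&+2M\sqrt s\int\mathcal E_p(f)\,dx\\
 &\le C\|Y(0)\|_1^2+\frac{C_M}{\sqrt s}\sup_t\|L^nPw(t)\|_0^2+O(e^{-cs}),
\end{aligned}
\end{equation}
where $C$ does not depend on $M$.
\end{Proposition}

We postpone the proof to Section 6.

We also need an elementary observation. Let finitely many vectors $q_i(x)$ depend
smoothly on $x$, and let $0$ be an interior point of the convex hull of the $q_i(x_0)$.
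Then the $q_i$ span the space near $x_0$, and there are smooth functions $c_i$ near
$x_0$ with
\begin{equation}\label{balance}
 c_i(x)>0,\qquad \sum_ic_i(x)q_i(x)=0 .
\end{equation}
Indeed, such a relation exists at $x_0$. To continue it, solve for the coefficients of a
basis chosen among the $q_i$ and keep the other coefficients constant.

\subsection{Local uniqueness for potentials}

Let $g$ be Euclidean. Put $\tau_i(x)=|x-y_i|$ and $p_i=d\tau_i$. Let $U_j$ correspond
to $v_j$.

\begin{Proposition}\label{P2}
Let $x_0$ be an interior point of the simplex with vertices $y_0,\dots,y_d$. Assume
\eqref{theta}, and \eqref{trans} for every $\tau_i$. Suppose that $v_1=v_2$ in
$\Omega^+$ and that, for all $i$,
\[
 U_1(T,x,y_i)=U_2(T,x,y_i),\qquad x\in\Omega^+,\quad T<\tau_i(x)+2t_0 .
\]
Then $v_1=v_2$ near $x_0$.
\end{Proposition}

\begin{proof}
Put $q=v_1-v_2$. Let $u_i^j$ be the function \eqref{front} for the source $y_i$ and the
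potential $v_j$. Let $P_i,L_i$ be the operators \eqref{P} for $A=\Delta-v_1$. By
\eqref{transport} and (F2),
\[
 P_i(u_i^1-u_i^2)=-qu_i^2,\qquad u_i^1(0)=u_i^2(0)=a_i .
\]
Hence $w_i=\partial_t(u_i^1-u_i^2)$ vanishes for $x\in\Omega^+$ and satisfies
\[
 P_iw_i=-q\,\partial_tu_i^2,\qquad L_iw_i(0)=-a_iq .
\]
In particular $\|L_iP_iw_i(t)\|_0\lesssim\|q\|_1$.

The origin is interior to the convex hull of the $p_i(x_0)$. So we can choose $c_i$ as in
\eqref{balance} with $\sum c_ip_i=0$. Apply Proposition \ref{P1} to $w_i$ with $n=1$,
$M=1$ and $b=-\sqrt{c_i}/a_i$. The function on the front is
\[
 f_i=\sqrt{c_i}\,f,\qquad f=e^{s\varphi}\chi q .
\]
Since $\mathcal B_p$ is linear in $p$, we have $\sum c_i\mathcal B_{p_i}(f)=0$. Only the
terms containing derivatives of $c_i$ remain, and so
\[
 s\,\Big|\sum_i\int\mathcal B_{p_i}(f_i)\,dx\Big|\lesssim s\|q\|_0\|q\|_1
 \lesssim\|q\|_1^2 .
\]
The $p_i$ span $\R^d$ and $\partial_{\omega_i}\varphi\neq0$. Therefore
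$\|q\|_1^2\lesssim\sum_i\int\mathcal E_{p_i}(f_i)\,dx$. Summing \eqref{main} over $i$
gives $\sqrt s\,\|q\|_1^2\lesssim\|q\|_1^2$. Thus $\|q\|_1=O(e^{-cs})$, and
$x_0\notin\supp q$ by \eqref{lower}.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose that $K=\supp(v_1-v_2)$ is not empty, and let $\hat K$ be its convex hull. The
set $\R^d\setminus\hat K$ is connected. By \eqref{ext} and elliptic unique continuation,
$R_1(\cdot,y_i,k)=R_2(\cdot,y_i,k)$ in this set. Hence $U_1=U_2$ there for all $T$.

Let $e$ be a unit normal to a facet of the simplex. Then $(x-y_i)\cdot e\ne0$ for every
interior point $x$ and every $i$. Fix $\eta>0$ so small that
$\vartheta_0=e\cdot x+\eta|x|^2$ satisfies $(x-y_i)\cdot\nabla\vartheta_0(x)\ne0$ on $K$
for all $i$. Let $x_0$ be a maximum point of $\vartheta_0$ on $K$ and put
$\vartheta=\vartheta_0-\vartheta_0(x_0)$. The set $\{\vartheta>0\}$ does not meet
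$\hat K$. Proposition \ref{P2} now gives $x_0\notin K$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Fix $y=y_i$. Let $\psi_j(\cdot,k)$ solve \eqref{eq} in $D$ with $v=v_j$, $E=k^2$ and
$[\psi_j]_\alpha=[R_0(\cdot,y,k)]_\alpha$. By the hypothesis and analytic continuation,
$\psi_1$ and $\psi_2$ have the same Cauchy data for large $\operatorname{Im}k$. By unique
continuation they agree in the connected set $D\setminus\hat K$, with $\hat K$ as above.

The function $\psi_j$ is the Fourier--Laplace transform of the solution $V_j$ of the
wave equation in $D$ with $[V_j]_\alpha=[U_0]_\alpha$ and $V_j=0$ for $T<0$. Here $U_0$
is the free wave. Thus $V_1=V_2$ in $D\setminus\hat K$.

Let $K_0\subset D$ be the convex hull of $\supp v_1\cup\supp v_2$. The difference
$V_j-U_j$ solves the homogeneous wave equation in $D$ with boundary data
$[U_0-U_j]_\alpha$. By finite speed of propagation it vanishes at $(T,x)$ whenever
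\[
 T<\min\{|y-z|+|z-z'|+|z'-x| : z\in K_0,\ z'\in\partial D\}.
\]
For $x\in K_0$ this minimum is strictly larger than $|y-x|$, since equality would force
$z'\in[z,x]\subset K_0$. Hence $V_j=U_j$ for $x$ near $K_0$ and $T<|x-y|+2t_0$, if $t_0$
is small. So the hypotheses of Proposition \ref{P2} hold at the point $x_0$ chosen in
the previous proof, and we reach the same contradiction.
\end{proof}

\section{Proof of Theorem \ref{T3}}

We extend an isometry across the level sets of $\vartheta$, using solutions of the
equation as coordinates. This general scheme is familiar from the anisotropic Calder\'on
problem; see \cite{LLS,O}. The local step is the following statement.

\begin{Proposition}\label{P3}
Under the assumptions of Theorem \ref{T3}, let $x_0\in\bar D$ and $d\vartheta(x_0)\ne0$.
Put $\Omega^+=\Omega\cap\{\vartheta>\vartheta(x_0)\}$. Let $F$ be a diffeomorphism of
$\Omega$ onto an open set such that, in $\Omega^+$,
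\[
 F^*g_2=g_1,\qquad v_2\circ F=v_1,\qquad R_2(F(\cdot),y_i,k)=R_1(\cdot,y_i,k)
\]
for all $i$ and all large $\operatorname{Im}k$. Then there is a smooth map $F'$ near
$x_0$ with $F'=F$ on $\Omega^+$, $F'^*g_2=g_1$ and $v_2\circ F'=v_1$.
\end{Proposition}

We prove this in Subsections 5.1--5.3. Subtract a constant so that $\vartheta(x_0)=0$,
and use $F$ to identify $\Omega$ with $F(\Omega)$. The two media, and the waves
$U_j(\cdot,\cdot,y_i)$, then agree over $\Omega^+$. In particular the media agree to
infinite order at $x_0$. We write $\tau_i^j$ for the distance from $y_i$ in medium $j$,
and $p_i=d\tau_i^1$.

\subsection{Choice of the sources}

Choose a finite subset of $\mathbb S^{d-1}\cap\{p_d\neq0\}$ that is symmetric under
$p\mapsto-p$ and whose tensors $p^{\otimes5}$ span the space of symmetric $5$-tensors.
The origin is interior to the convex hull of these tensors. This property, and the
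condition $p_d\ne0$, survive if every point of the set is moved by at most some
$\varepsilon_d>0$. This is the constant in (B).

Rotate this set so that the last axis points along $d\vartheta(x_0)$, and use (B). We
obtain a set $J$ of indices with the following properties. The point $x_0$ is regular for
$y_i$, $i\in J$, in medium 1. Each $\tau_i^1$, $i\in J$, satisfies \eqref{trans}.
Finally, by \eqref{balance}, near $x_0$ we have
\begin{equation}\label{five}
 \sum_{i\in J}c_i(x)\,p_i(x)^{\otimes5}=0,\qquad c_i>0,
\end{equation}
and the tensors $p_i^{\otimes5}$ span. Hence a homogeneous polynomial of degree at most
$5$ that vanishes at all the $p_i$ is zero. Contracting \eqref{five} twice gives
$\sum c_ip_i=0$. Since the $p_i$ span, some $d+1$ of them are affinely independent.

\begin{Lemma}\label{L1}
For $i\in J$, the point $x_0$ is also regular for $y_i$ in medium 2, and
$\tau_i^1=\tau_i^2$ in $\Omega^+$ near $x_0$.
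\end{Lemma}

\begin{proof}
We drop the index $i$ and put $T_0=\tau^1(x_0)$. First, $F(x_0)\ne y$, because $R_1$ is
bounded near $x_0$ while $R_2$ tends to infinity at $y$.

The singular support of $U_2$ contains the front $T=\tau^1(x)$ over $\Omega^+$. It is
closed, so it contains $(T_0,x_0)$. Hence $T':=\tau^2(x_0)\le T_0$.

Let $\gamma$ be any minimizing $g_2$-geodesic from $y$ to $x_0$, extended beyond $x_0$.
By \eqref{theta}, at $T'$ either $(\vartheta\circ\gamma)'\neq0$ or
$(\vartheta\circ\gamma)''>0$. So there are times $T$ arbitrarily close to $T'$ with
$\gamma(T)\in\Omega^+$. At such times the lift of $\gamma$ lies in the wave front set of
$U_2$, by (F1), and hence in that of $U_1$. Now (F1) gives $T\ge\tau^1(\gamma(T))$, so
$T'=T_0$. Then (F2) gives
\begin{equation}\label{graph}
 T=\tau^1(\gamma(T)),\qquad \dot\gamma(T)^\flat=d\tau^1(\gamma(T)).
\end{equation}
Letting $T\to T_0$ we get $\dot\gamma(T_0)^\flat=d\tau^1(x_0)$. Thus $\gamma$ is unique.

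Consider the immersion $(T,\theta)\mapsto(T,\gamma_\theta(T),\dot\gamma_\theta(T)^\flat)$,
where $\theta$ is the initial direction of a $g_2$-geodesic from $y$. The argument above
proves \eqref{graph} for all $(T,\theta)$ near $(T_0,\dot\gamma(0))$ with
$\gamma_\theta(T)\in\Omega^+$. These parameters form an open set that accumulates at
$(T_0,\dot\gamma(0))$. By continuity, the differential of the immersion at that point
takes values in the tangent space of the graph $\{(\tau^1(x),x,d\tau^1(x))\}$. This
tangent space projects injectively to the $x$-space. So $x_0$ is not a conjugate point.

Both waves now satisfy (F2) at $x_0$. Their fronts agree over $\Omega^+$, which proves
the last assertion.
\end{proof}

\subsection{A normal form}

Choose $i_0,\dots,i_d\in J$ with $p_{i_0}(x_0),\dots,p_{i_d}(x_0)$ affinely independent,
and put $\psi^j_a=R_j(\cdot,y_{i_a},i\kappa)$. By (F3), for a large fixed $\kappa$ we
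have $\psi_0^1>0$ near $x_0$, and the functions
\[
 x_j^a=\psi_a^j/\psi_0^j,\qquad a=1,\dots,d,
\]
are coordinates near $x_0$ for $j=1$. These functions for $j=1$ and $j=2$ agree in
$\Omega^+$, so the same is true for $j=2$.

Since $(-\Delta_{g_j}+v_j+\kappa^2)\psi_a^j=0$ near $x_0$, we have
\[
 (\psi_0^j)^{-1}(\Delta_{g_j}-v_j)\,\psi_0^j=\mathcal D_j+\kappa^2,\qquad
 \mathcal D_j=\Delta_{g_j}+2\langle d\log\psi_0^j,d\,\cdot\,\rangle_{g_j},
\]
and $\mathcal D_jx_j^a=0$. Write medium $j$ in the coordinates $x_j$ and divide its waves
by $\psi_0^j$. The new waves solve $(\partial_T^2-A_j)U=0$, where
\begin{equation}\label{normal}
 A_j=g_j^{ab}\partial_a\partial_b+\kappa^2 .
\end{equation}
They still agree over $\Omega^+$, and (F2) still gives \eqref{front} and
\eqref{transport} for them. The potential no longer appears.

It is enough to prove that in these coordinates
\begin{equation}\label{goal}
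 h^{ab}:=g_1^{ab}-g_2^{ab}=0\quad\text{near }x_0 .
\end{equation}
Indeed, $\Theta=x_2^{-1}\circ x_1$ is then an isometry, equal to the identity on
$\Omega^+$, which carries $\mathcal D_1$ to $\mathcal D_2$. Comparing first order terms
gives $d\log\psi_0^1=d\log(\psi_0^2\circ\Theta)$. The equation for $\psi_0^j$ then gives
$v_1=v_2\circ\Theta$. So we may take $F'=F\circ\Theta$.

\subsection{Proof of (\ref{goal})}

We use Subsection 4.1 with $g=g_1$ and $A=A_1$. Put
\[
 \Delta_1=g_1^{ab}\partial_a\partial_b,\qquad H^{ab}=\Delta_1h^{ab},\qquad
 \sigma_i=\tau_i^1-\tau_i^2\quad(i\in J).
\]
Let $u_i^j$ be the functions \eqref{front} for the waves just constructed, and put
$w_i=u_i^1-u_i^2$ and $a_i=u_i^2(0)>0$. All of $h$, $\sigma_i$, $w_i$ vanish for
$x\in\Omega^+$. Let $P_i,L_i$ be the operators \eqref{P} of medium 1.

Subtracting the eikonal equations of the two media gives
\begin{equation}\label{eik}
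 2\partial_{\omega_i}\sigma_i=-h(p_i,p_i)+Q_i,\qquad
 Q_i=h(d\sigma_i,\,d\tau_i^1+d\tau_i^2)+|d\sigma_i|_{g_1}^2 .
\end{equation}
Subtracting the equations \eqref{transport} and using \eqref{normal} gives
\begin{align}
 P_iw_i&=-(\partial_tu_i^2)\,\Delta_1\sigma_i+\Rr_1\sigma_i+\Rr_0h,\label{Pw}\\
 L_iw_i(0)&=-a_i\,\Delta_1\sigma_i+\Rr_1\sigma_i+\Rr_0h .\label{Lw}
\end{align}

The quadratic term $Q_i$ is controlled by the next lemma, which is proved in Section 6.

\begin{Lemma}\label{L2}
Let $\mathbf h\in C_c^\infty(\Omega)$ be vector valued and put
$\mathcal N(s)=\|e^{s\varphi}\mathbf h\|_{L^2}$. Suppose that
$\mathcal N(s)=O(s^{-l})$ for every $l$ and that $s^{-1}\log\mathcal N(s)\to0$. Then for
every $n$ there is a sequence $s\to\infty$ along which
\[
 \big\|e^{s\varphi}\,|\partial^\beta\mathbf h|\,|\partial^{\beta'}\mathbf h|\big\|_{L^2}
 \le s^{-n}\mathcal N(s),\qquad |\beta|,|\beta'|\le n .
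\]
\end{Lemma}

Suppose that \eqref{goal} is false, and take $\mathbf h=\chi\cdot(h,(\sigma_i)_{i\in J})$.
This function vanishes to infinite order at $x_0$, and $\varphi\le-\epsilon|x-x_0|^2$ on
its support. So the first hypothesis of the lemma holds. The second follows from
\eqref{lower}. From now on $s$ runs along the sequence given by the lemma with $n=6$. Put
\[
 W=\|H\|_1+s^{-2}\mathcal N(s).
\]
Then $\|Q_i\|_3\le Cs^{-1}W$, and every term $O(e^{-cs})$ is $O(s^{-l}W^2)$ for all $l$.
From \eqref{e3}, \eqref{e1} and \eqref{eik} we obtain
\begin{equation}\label{sizes}
 \|h\|_3\lesssim s^{1/2}W,\qquad
 \|h\|_2+\|\sigma_i\|_3+\|L_i\sigma_i\|_2\lesssim s^{-1/2}W .
\end{equation}

\emph{The value on the front.} Apply $L_i$ to \eqref{Lw}, commute it with $\Delta_1$, and
use \eqref{eik}. This gives
\[
 L_i^2w_i(0)=a_iH(p_i,p_i)+\Rr_2\sigma_i+\Rr_1h-a_i\Delta_1Q_i .
\]
By \eqref{sizes},
\begin{equation}\label{trace}
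 \|a_i^{-1}L_i^2w_i(0)-H(p_i,p_i)\|_1\lesssim s^{-1/2}W .
\end{equation}

\emph{The right-hand side.} Apply $L_i^2$ to \eqref{Pw} and commute in the same way:
\[
 L_i^2P_iw_i=(\partial_tu_i^2)\,L_i\big(H(p_i,p_i)\big)
 +\Rr_2L_i\sigma_i+\Rr_2\sigma_i+\Rr_2h+\Rr_3Q_i .
\]
By \eqref{sizes},
\begin{equation}\label{rhs}
 \sup_t\|L_i^2P_iw_i(t)\|_0\lesssim W .
\end{equation}

\emph{Cancellation.} Apply Proposition \ref{P1} to $w_i$ with $n=2$ and
$b=\sqrt{c_i}/a_i$, where $c_i$ are the functions in \eqref{five}. Let $f_i$ be the
resulting function on the front, and put $\mathbf f=e^{s\varphi}\chi H$. By
\eqref{trace},
\begin{equation}\label{approx}
 (\partial f_i,\ sf_i)=\sqrt{c_i}\,\big((\partial\mathbf f)(p_i,p_i),\
 s\,\mathbf f(p_i,p_i)\big)+O_{L^2}(s^{-1/2}W).
\end{equation}
Insert the main term of \eqref{approx} into \eqref{B}. At each point $x$ the result is
$c_i$ times a homogeneous polynomial of degree $5$ in $p_i$, whose coefficients do not
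depend on $i$. By \eqref{five} these terms sum to zero. Hence
\begin{equation}\label{cancel}
 s\,\Big|\sum_{i\in J}\int\mathcal B_{p_i}(f_i)\,dx\Big|\le C\sqrt s\,W^2 .
\end{equation}

\emph{Coercivity.} Now insert the main term of \eqref{approx} into \eqref{E}. The values
at the points $p_i$ control every quadratic or cubic form. Therefore the sum over $i$
controls $s^2|\mathbf f|^2$ and $|S\mathbf f|^2$, where $S\mathbf f$ is the
symmetrization in $a,b,c$ of $g_1^{ae}\partial_e\mathbf f^{bc}$. The symbol of $S$
multiplies a quadratic form by a nonzero linear form, so it is injective. By the
Plancherel theorem with coefficients frozen at $x_0$, we have
$\|\partial\mathbf f\|_{L^2}\le C\|S\mathbf f\|_{L^2}$ if $\Omega$ is small. Thus
\begin{equation}\label{coerc}
 \sum_{i\in J}\int\mathcal E_{p_i}(f_i)\,dx\ge c\|H\|_1^2-Cs^{-1}W^2 .
\end{equation}

Sum \eqref{main} over $i\in J$ and use \eqref{trace}, \eqref{rhs}, \eqref{cancel} and
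\eqref{coerc}. We get
\[
 cM\sqrt s\,\|H\|_1^2\le\big(C\sqrt s+C_Ms^{-1/2}\big)W^2,
\]
with $c$ and $C$ independent of $M$. Choose first $M$ and then $s$ large. Then
$\|H\|_1\le W/2$, that is, $W\le2s^{-2}\mathcal N(s)$. But \eqref{sizes} gives
$\mathcal N(s)\le CW$. This is impossible for large $s$. We have proved \eqref{goal}, and
with it Proposition \ref{P3}. \hfill$\square$

\subsection{The global isometry}

By (A), all critical points of $\vartheta$ in the connected set $\bar D$ are
nondegenerate minima, and they lie in $D$. So there is exactly one, say $x_*$. For
$\vartheta(x_*)\le m\le0$ put
\[
 \Omega_m=\R^d\setminus\{x\in\bar D:\vartheta(x)\le m\}.
\]
The gradient flow of $\vartheta$ shows that $\Omega_m$ is connected. Call $m$
\emph{good} if there is a smooth map $F:\Omega_m\to\R^d$, equal to the identity outside
$\bar D$, with $F^*g_2=g_1$ and $v_2\circ F=v_1$. Such a map is unique, because two local
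isometries of a connected set that agree on an open subset coincide. The value $0$ is
good. By uniqueness, the infimum $m$ of the good values is good as well.

The functions $R_2(F(\cdot),y_i,k)$ and $R_1(\cdot,y_i,k)$ solve the same elliptic
equation in $\Omega_m$ outside the discrete set $F^{-1}(y_i)$. By \eqref{ext} and unique
continuation they coincide there. In particular $F^{-1}(y_i)=\{y_i\}$, since $R_1$ has no
other singularity.

Suppose that $m>\vartheta(x_*)$, and let $\vartheta(x_0)=m$. Take $x_1$ close to $x_0$ on
the geodesic that leaves $x_0$ in the direction $\nabla\vartheta$. If $x\in\Omega_m$ is
close to $x_0$, then $\vartheta$ increases along the short geodesic from $x$ to $x_1$.
This geodesic therefore lies in $\Omega_m$, and
\begin{equation}\label{exp}
 F(x)=\exp^{g_2}_{F(x_1)}\Big(dF(x_1)\,(\exp^{g_1}_{x_1})^{-1}x\Big).
\end{equation}
The right side is smooth in a full neighbourhood of $x_0$. By continuity its differential
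at $x_0$ is an isometry, so it is a local diffeomorphism. Proposition \ref{P3} now
extends $F$ to a neighbourhood of $x_0$ as an isometry that matches the potentials.

Cover the compact level set $\{\vartheta=m\}$ by finitely many such neighbourhoods, each
a product in the coordinates of the gradient flow. Every component of an overlap meets
$\Omega_m$, so the extensions agree on the overlaps. This produces a good value smaller
than $m$, a contradiction.

Hence $m=\vartheta(x_*)$, and $F$ is defined on $\R^d\setminus\{x_*\}$. Take
$x_1\neq x_*$ close to $x_*$. Formula \eqref{exp} holds for those $x$ near $x_*$ whose
geodesic to $x_1$ misses $x_*$. These points are dense, so the formula extends $F$
smoothly across $x_*$. We have obtained a local isometry between the complete manifolds
$(\R^d,g_1)$ and $(\R^d,g_2)$. It is a covering map, and hence a diffeomorphism. This
proves Theorem \ref{T3}. \hfill$\square$

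\section{Proofs of Proposition \ref{P1} and Lemma \ref{L2}}

\begin{proof}[Proof of Proposition \ref{P1}]
Let $G$ be the inverse of the Lorentzian metric $-dT^2+g$. In the coordinates $(t,x)$,
\[
 G(df,df)=|d_xf|_g^2-2\,\partial_tf\,\partial_\omega f .
\]
Put $\Box f=\dv(G\,df)$, where the divergence is taken with respect to $dt\,dx$. Then
$\Box+P$ is an operator of first order.

\emph{Step 1: commutation along the rays.} The operator $L$ commutes with $L\partial_t$.
So $[P,L]=[L,A]$ is of type $\Rr_2$, and $Y_0=L^nw$ satisfies
\[
 PY_0=L^nPw+\sum_{l<n}\Rr_2L^lw .
\]
We estimate the last sum at each fixed $t$. Since $Aw=L\partial_tw-Pw$,
\[
 AL^{n-1}w=\partial_tY_0-L^{n-1}Pw+(n-1)\Rr_2w .
\]
By \eqref{e2} and \eqref{e1},
\[
 \|L^{n-1}w\|_2\lesssim\|\partial_tY_0\|_0+\|L^nPw\|_0+\|Y_0\|_1+(n-1)\|w\|_2 .
\]
If $n=2$, the last term is absorbed, because $\|w\|_2\lesssim s^{-1}\|Lw\|_2$. Multiplying
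$Y_0$ by $b$ and replacing $P$ by $-\Box$ adds only first order terms. Hence, uniformly
in $t$,
\begin{equation}\label{comm}
 \|\Box Y\|_0\lesssim\|\partial_tY\|_0+\|Y\|_1+\|L^nPw\|_0 .
\end{equation}

\emph{Step 2: the Carleman identity.} Choose $\mu>0$ with
$\Hess_g\varphi(x_0)\ge\mu g$, and put
\[
 \Phi(t,x)=\varphi(x)+\lambda t-\frac{\mu}{16}\,t^2,\qquad \lambda=\frac{M}{\sqrt s}.
\]
Set $X=G\,d\Phi$, $Q=G(d\Phi,d\Phi)$ and $\theta=\dv X-\mu$. Below, $\Hess\Phi$ is the
Lorentzian Hessian, and covectors are identified with vectors by means of $G$.

Let $\eta(t)$ equal $1$ for $t\le t_0/2$ and $0$ near $t_0$. Put
$z=e^{s\Phi}\eta\chi Y$, so that $z(0,\cdot)=f$. Then
\[
 e^{s\Phi}\Box(\eta\chi Y)+s\mu z=S_1z+sS_2z,
\]
where
\[
 S_1z=\Box z+s^2Qz,\qquad S_2z=-2Xz-\theta z .
\]
We have $\mathcal L_XG=-2\Hess\Phi$ and $XQ=2\Hess\Phi(X,X)$. The product rule therefore
gives the pointwise identity
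\begin{equation}\label{ident}
\begin{aligned}
 S_1z\cdot S_2z={}&-\dv\mathcal J+2\Hess\Phi(dz,dz)-\mu\,G(dz,dz)\\
 &+s^2\big(2\Hess\Phi(X,X)+\mu Q\big)z^2+z\,G(d\theta,dz),
\end{aligned}
\end{equation}
where
\[
 \mathcal J=2(Xz)\,G\,dz-G(dz,dz)\,X+s^2Qz^2X+\theta z\,G\,dz .
\]

Consider the point $(t,x)=(0,x_0)$ with $\lambda=0$. There
$\Hess\Phi=\Hess_g\varphi-\frac\mu8dt^2$. For a vector $\xi$ with components
$(\xi^T,\xi^x)$ in the coordinates $(T,x)$ we have
$dt(\xi)^2\le2(|\xi^T|^2+|\xi^x|_g^2)$. Hence
\[
 2\Hess\Phi(\xi,\xi)-\mu\big(|\xi^x|_g^2-|\xi^T|^2\big)
 \ge\frac\mu2\big(|\xi^T|^2+|\xi^x|_g^2\big).
\]
Also $Q=|d\varphi|^2_g>0$ at this point. Taking $\xi=X$, we see that the coefficient of
$s^2z^2$ in \eqref{ident} is positive. Both positivity properties persist on
$[0,t_0]\times\Omega$ if $t_0$, $\Omega$ and $\lambda$ are small.

Integrate \eqref{ident} over $t>0$ and use
$\|S_1z+sS_2z\|^2\ge2s\int S_1z\cdot S_2z$. For large $s$ we obtain
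\begin{equation}\label{carl}
 cs\iint\big(|\partial_{t,x}z|^2+s^2z^2\big)+s\int_{t=0}\mathcal J^t\,dx
 \le\iint\big|e^{s\Phi}\Box(\eta\chi Y)\big|^2 .
\end{equation}

\emph{Step 3: the term on the front.} At $t=0$ we have
\begin{gather*}
 (G\,dz)^t=-\partial_\omega f,\qquad X^t=-\partial_\omega\varphi,\qquad
 Q=|d\varphi|^2-2\lambda\,\partial_\omega\varphi,\\
 Xz=\langle d\varphi,df\rangle-\lambda\,\partial_\omega f
   -\partial_\omega\varphi\,\partial_tz .
\end{gather*}
When these are inserted into $\mathcal J^t$, the terms with $\partial_tz$ cancel. What
remains is
\begin{equation}\label{Jt}
 \mathcal J^t=\mathcal B_p(f)+2\lambda\,\mathcal E_p(f)-\theta f\,\partial_\omega f .
\end{equation}
The last term satisfies $s\int|\theta f\,\partial_\omega f|\le C\|Y(0)\|_1^2$. Here $C$
does not depend on $M$ once $\lambda\le1$.

\emph{Step 4: conclusion.} On the part of $\supp Y$ where $\eta\chi\neq1$ we have
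$\Phi\le-c$ for large $s$. So the cutoffs contribute $O(e^{-cs})$. By \eqref{comm}, the
right side of \eqref{carl} is then at most
\[
 C\iint\big(|\partial_{t,x}z|^2+s^2z^2\big)
 +C\sup_t\|L^nPw(t)\|_0^2\int_0^\infty e^{2M\sqrt s\,t-\mu st^2/8}\,dt+O(e^{-cs}).
\]
The first term is absorbed by the left side of \eqref{carl}. The integral in the second
term equals $C_Ms^{-1/2}$. Since $s\lambda=M\sqrt s$, formula \eqref{Jt} now gives
\eqref{main}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L2}]
Let $B$ be the ball of radius $1/s$ about a point $x\in\supp\mathbf h$. Rescale $B$ to
the unit ball and interpolate between $L^2$ and $C^l$, with $l$ large. Since $\mathbf h$
is a fixed smooth function, we get
\[
 |\partial^\beta\mathbf h(x)|\le Cs^C\|\mathbf h\|_{L^2(B)}^{3/4},\qquad|\beta|\le n .
\]
The function $s\varphi$ varies by $O(1)$ on $B$. Therefore
\[
 e^{s\varphi(x)}|\partial^\beta\mathbf h(x)|\,|\partial^{\beta'}\mathbf h(x)|
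 \le Cs^C\mathcal N(2s/3)^{3/2}.
\]
Put $\Gamma(s)=-s^{-1}\log\mathcal N(s)$. Then $\Gamma(s)\to0$ and
\[
 \mathcal N(2s/3)^{3/2}=\mathcal N(s)\,e^{-s(\Gamma(2s/3)-\Gamma(s))}.
\]
If the lemma were false, there would be a constant $C'$ such that
\[
 \Gamma(2s/3)-\Gamma(s)\le C's^{-1}\log s\qquad\text{for all large }s .
\]
Sum this inequality at the points $(3/2)^js$, $j\ge1$, and use $\Gamma\to0$. The result
is $\Gamma(s)\le C''s^{-1}\log s$, that is, $\mathcal N(s)\ge s^{-C''}$. This contradicts
the first hypothesis.
\end{proof}

\end{document}
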